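# Stability of Kitaev's honeycomb spin liquid and of its non-Abelian phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that vortices have a uniform energy gap throughout the gapless phase of Kitaev's honeycomb model, with no mirror symmetry assumed. We then show that the spin liquid survives every weak finite-range perturbation with translation and inversion symmetry. Either the Dirac cones persist, or they acquire a mass and the system enters the gapped Ising topological phase. For a weak Zeeman field we show that the gap is asymptotic to $|c\,h_xh_yh_z|$ whenever an explicit constant $c$ is nonzero. We prove $c\neq0$ for all but finitely many values of an added plaquette coupling. The method is an exact renormalization group in operator norm.

## 1. Results

### The model

Place a spin ½ on each site of $(\mathbb Z/L)^2$, with $L\in4\mathbb N$. Call a site even if its coordinate sum is even. Join each even site $j$ to $j+\delta_\alpha$ by a bond of type $\alpha$, where $\delta_x=(1,0)$, $\delta_y=(-1,0)$ and $\delta_z=(0,1)$. This is the honeycomb torus. For a bond $e=jl$ of type $\alpha$, put $K_e=\sigma_j^\alpha\sigma_l^\alpha$. Let $N$ count the vortices, that is, the hexagons on which Kitaev's conserved plaquette operator equals $-1$. Set
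$$H_0=-\sum_eJ_{\alpha(e)}K_e+gN,\qquad g\ge0 .$$
Kitaev's model [1] is $g=0$. We assume that the $J_\alpha$ have a common sign and that their moduli satisfy the strict triangle inequalities. This is the gapless phase B.

We write $E_0\le E_1\le\cdots$ for eigenvalues, and $\Sigma v$ for the sum of all even translates of an operator $v$. *Inversion* means point reflection in the midpoint of a bond.

### Previous work

Kitaev [1] solved each flux sector and computed vortex energies numerically. He argued by formal perturbation theory that a magnetic field produces a gapped non-Abelian phase. Lieb's theorem [2] identifies the optimal flux but gives no gap. It also needs a mirror symmetry, which generic couplings lack [3].

Goller and Porta [4] and Bachmann, Goller and Porta [5] proved vortex gaps for square-lattice gauge theories with conserved fluxes, including a gauged Chern insulator. The authors of [5] note that, to their knowledge, no uniform vortex gap or many-body gap has been established for Kitaev's model.

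Existing stability theorems cover frustration-free systems [6], gapped free fermions [7], and Dirac fermions with no gauge field [8]. They do not apply to a Dirac or chiral spin liquid whose vortices become dynamical.

### New results

Section 2 defines *free Hamiltonians*. They conserve all fluxes, are quadratic in Kitaev's Majorana fermions, and have two Dirac cones with a mass $m$. That section also defines the first-order mass $\mathfrak m(v)$, an explicit linear functional.

We say that a sequence of Hamiltonians, indexed by $L$, is **in the Ising phase** if the following hold.

1. $E_2-E_0=O(L^{-\infty})$, and $E_3-E_0$ is bounded below uniformly in $L$.
2. Every local observable, compressed to the three lowest states, is a scalar up to $O(L^{-\infty})$.
3. A unitary maps the span of these states, up to $O(L^{-\infty})$, to the corresponding space of a free Hamiltonian with Chern number $\pm1$. It is generated by an interaction that decays faster than any power, uniformly in $L$.

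**Theorem 1 (vortex gap).** There is $\Delta>0$ such that $H_0\ge E_0(H_0)+\Delta N$ for all large $L$.

**Theorem 2 (stability of the spin liquid).** Let $v=v^*$ have range $r_0$ and $\|v\|\le1$, and let $H=H_0+\lambda\Sigma v$ be inversion symmetric. For $0<\lambda\le\lambda_0(J,g,r_0)$ and $L\ge L_0(\lambda)$, there is a free Hamiltonian $H^{\rm f}$ of size at most $\sqrt\lambda$, depending on $L$, such that for every $j$
$$\big|(E_j-E_0)(H)-(E_j-E_0)(H^{\rm f})\big|\le\sqrt\lambda\,(E_j-E_0)(H^{\rm f})+L^{-1.3}.$$
Its mass satisfies $|m-\lambda\mathfrak m(v)|\le\lambda^{1.9}$. If $H$ is time-reversal invariant, then $m=0$ exactly.

The additive error is far below the Dirac level spacing $1/L$. So weak Heisenberg and $\Gamma$ couplings, for example, preserve the gapless spin liquid.

**Theorem 3 (non-Abelian phase).** If also $\mathfrak m(v)\ne0$, then $H$ is in the Ising phase for small $\lambda$, and
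$$E_3-E_0=(1+o(1))\,\lambda|\mathfrak m(v)|.$$
Kitaev's three-spin term has $\mathfrak m(v)\neq0$. For that choice the phase also survives every sufficiently weak additional finite-range perturbation, with no symmetry assumed.

**Theorem 4 (magnetic field).** For each $J$ there is a real-analytic function $c(g)$, given by (12), with finitely many zeros on $[0,\infty)$. Let $\vec n$ be a unit vector with $c(g)n_xn_yn_z\neq0$. Then $H_0-h\sum_j\vec n\cdot\vec\sigma_j$ is in the Ising phase for all small $h>0$, and
$$E_3-E_0=(1+o(1))\,|c(g)\,n_xn_yn_z|\,h^3 .$$

In Theorems 3 and 4, $o(1)$ refers to $L\to\infty$ followed by $\lambda\to0$ or $h\to0$.

Theorems 1–3 include $g=0$. Theorem 4 is unconditional for all sufficiently small $g>0$, but **we do not prove $c(0)\ne0$**. For the unmodified model it reduces Kitaev's prediction to the non-vanishing of that one number; see [9] for numerical evidence of an $h^3$ gap. We identify the phase through property 3 and do not rederive the braiding rules of [1].

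**Method.** Theorem 1 comes from quantifying the loss in the reflection inequality. For the other theorems we decompose the perturbation at each length scale into five parts:

- a quadratic term;
- a term that acts only near vortices;
- a commutator;
- a product of energy-raising and energy-lowering operators;
- a smaller remainder.

By a lemma of Buchholz [10], the fourth part is form-bounded by the full interacting Hamiltonian, so it can be deleted. We also use the phase-space estimates of Buchholz and Wichmann [11], spectral filters [12], and the iteration of Bravyi, Hastings and Michalakis [6].

## 2. Free Hamiltonians

### Majorana representation

We recall the solution from [1, 13]. Write $\sigma_j^\alpha=ib_j^\alpha c_j$, with the constraint $b_j^xb_j^yb_j^zc_j=1$. Then $K_{jl}=-iu_{jl}c_jc_l$ for $j$ even, where $u=\pm1$. A hexagon is a vortex when the product of $u$ around it is $-1$. The spin Hilbert space is the direct sum, over gauge classes of $u$, of one parity half of the Fock space of the $c_j$. We call these halves *physical*.

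There are four vortex-free, or *flat*, classes. Let $Q_*$ project onto them, and let $u_0$ be the class that is antiperiodic in both directions. Let $B_r$ be the ball of radius $r$ about a fixed bond midpoint. Let $Q_r$ project onto the absence of vortices meeting $B_r$.

A flux-conserving Pauli string in $B_r$, with $r\le L/4$, flips a coboundary of bonds. After multiplication by constraints it is therefore a monomial in nearby $u$'s and $c$'s. So for $T$ supported in $B_r$, the operator $Q_*TQ_*$ acts as an even polynomial $\bar T$ in the $c_j$ with $j\in B_{r+3}$, in the gauge where $u=1$ there.

Conversely, an even polynomial $D$ has a *lift* $\hat D$ of the same norm: insert Wilson lines and multiply by the projection $Q_{r'}$ of a larger ball. Applying these facts to $T^*T$ gives
$$\|TQ_{r+5}\|=\|TQ_*\|=\text{the norm of $T$ on any one flat class.}\tag{1}$$

A **free Hamiltonian of size $\delta$** is $H^{\rm f}=H_0+\sum_i\Sigma\hat D_i$. Here the $D_i$ are self-adjoint, inversion-symmetric quadratic forms, $\hat D_i$ is supported in $B_{r_i}$ with $1\le r_i\le L/10$, and
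$$\sum_i\|D_i\|\,r_i^{3.1}\le\delta .$$
We always take $\delta$ small.

In the class $u$ we have $H^{\rm f}=\frac14\sum(\mathsf A_u)_{jl}c_jc_l+gN$, with $\mathsf A_u$ Hermitian and imaginary. Its Fock vacuum has energy $E(u)=-\frac14\operatorname{Tr}|\mathsf A_u|+gN$. The matrix of $D_i$ has trace norm $4\|D_i\|$. Hence, for 1-Lipschitz $\phi$ and $0\le\mu\le1/\max r_i$,
$$\|e^{\mu\phi}\mathsf A_ue^{-\mu\phi}-\mathsf A_u\|\le C\mu .\tag{2}$$
This gives the usual Combes–Thomas and finite-speed propagation bounds.

### Symbol and parity

On flat classes, inversion symmetry makes the $2\times2$ symbol traceless: $\mathsf A(k)=\vec d(k)\cdot\vec\tau$. It is within $C\delta$ of Kitaev's symbol in $C^1$. So $(d_1,d_2)$ has exactly two zeros $\pm k_*$, both nondegenerate. Define the **mass** $m=d_3(k_*)=-d_3(-k_*)$. Then
$$|\vec d(k)|\asymp|m|+\operatorname{dist}(k,\pm k_*),\qquad\min|\vec d|=(1+O(\delta))|m|.\tag{3}$$
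If $m\ne0$, the north pole has one regular preimage under $\vec d/|\vec d|$, so the Chern number is $\pm1$. Time reversal is antilinear and changes the sign of $c_j$ on odd sites, so it forces $d_3=0$.

*The vacuum is physical in exactly three flat classes, including $u_0$.* To see this, note that the product of the plaquette operators between two adjacent rows is $\pm\prod\sigma^z$ over those rows. The sign does not depend on the rows and $L/2$ is even, so $\prod_{z\text{-bonds}}K_e=1$ on flat states. Thus the vacuum of the model with $J_x=J_y=0$ is physical.

Relative to that model, the vacuum parity can change only at the four momenta with $k=-k$. At each of them it changes exactly when $J_z\pm J_x\pm J_y$ has the sign opposite to $J_z$. This happens for exactly one of them. All four lie in the doubly periodic class, which proves the claim.

### Wick expansion

Let $P_+$ be the positive spectral projection of $\mathsf A_{u_0}$. At a zero of $\vec d$, choose it of rank one and with $P_++\bar P_+=1$. Let $\omega$ be the corresponding vacuum state. For real $e$,
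$$c(e)=\sum_je_jc_j=\sqrt2\,\big(\xi^*(P_+e)+\xi(P_+e)\big),$$
where $\xi$ denotes annihilation operators.

Put $\partial_eT=\frac12(c(e)T\mp Tc(e))$, with the upper sign for even $T$. This depends only on the restriction of $e$ to the support of $T$. For real $e$ we have $\|\partial_eT\|\le\|e\|\|T\|$. On Wick monomials $\partial_e$ acts as a Grassmann derivative. So in any real orthonormal basis $(e_i)$ of the support,
$$T=\sum_{I=\{i_1<\dots<i_n\}}\alpha_I:\!c(e_{i_1})\cdots c(e_{i_n})\!:\,,\qquad \alpha_I=\omega(\partial_{e_{i_n}}\!\cdots\partial_{e_{i_1}}T),\qquad|\alpha_I|\le\|T\|.\tag{4}$$

Take the quadratic part of (4) for $\bar T$ and sum it over translations. Define $\mathfrak m^{\rm f}(T)$ as the $\tau_3$-component of the resulting symbol at $k_*$. It is a fixed linear combination of the two numbers $\omega(\partial_{\bar e}\partial_e\bar T)$, where $e$ is the plane wave of momentum $k_*$ on either sublattice. Let $\mathfrak m$ be its limit as $L\to\infty$ for $H^{\rm f}=H_0$. The functional $\mathfrak m$ vanishes on time-reversal invariant self-adjoint operators. It also vanishes on commutators with $H_0$, because $\mathsf A(k_*)=0$.

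Finally, two quasi-free states satisfy
$$|\omega(T)-\omega'(T)|\le C\|T\|\,\|\text{difference of covariances on }\operatorname{supp}T\|_1\tag{5}$$
(compare [14]). To prove this, interpolate the covariances linearly. By Wick's theorem $\dot\omega_t(T)=\sum_{j<l}\dot\omega_t(c_jc_l)\,\omega_t(\partial_l\partial_jT)$. Evaluate this in a basis that makes the difference block diagonal.

## 3. The vortex gap

**Proposition 5.** There is $\Delta>0$ such that, for all free Hamiltonians of small size and all large $L$, we have $E(u)\ge E(u_0)+\Delta N(u)$ whenever $N(u)>0$.

The vacuum of $u_0$ is physical, so this implies Theorem 1.

*Proof.* We may take $g=0$ and $J_\alpha>0$. For $0\le s\le1$ let
$$f_s(t)=\frac1\pi\int_0^\infty\log\frac{\max(y,s)^2+t^2}{y^2}\,dy .$$
Then $f_0(t)=|t|$, $|f_s'|\le1$, and $\partial_sf_s=\frac2\pi\frac{s^2}{s^2+t^2}$.

**Step 1: a strict reflection inequality.** For $H_0$, the matrix $\mathsf A_u$ is unitarily equivalent to the real symmetric matrix with entries $2J_\alpha u_e$. Let $\mathcal C$ be the finite class of such matrices in which each row may carry either alternating pattern of $J_x,J_y$.

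Cut the torus along two opposite rows of hexagons, and identify the two halves by reflection. After a gauge transformation, a matrix in $\mathcal C$ has the form
$$T(A,B)=\begin{pmatrix}A&C\\C&-B\end{pmatrix},\qquad C=2J_z\,1_{\rm boundary}.$$
Both $T(A,A)$ and $T(B,B)$ lie in $\mathcal C$ and have no vortices on the cut. If $T(A,B)$ has $n$ vortices on the cut, then
$$N(A,B)=\tfrac12N(A,A)+\tfrac12N(B,B)+n .$$

Put $X=C^{1/2}(iy-A)^{-1}C^{1/2}$, and define $Y$ likewise from $B$. Let $\mathcal L(A,B)=\log\det(y^2+T(A,B)^2)$. By the Schur complement formula,
$$\tfrac12\mathcal L(A,A)+\tfrac12\mathcal L(B,B)-\mathcal L(A,B)=\log\frac{\det(1+X^*X)\det(1+Y^*Y)}{|\det(1+Y^*X)|^2}.$$
Hua's identity reads
$$1+X^*X-(1+X^*Y)(1+Y^*Y)^{-1}(1+Y^*X)=(X-Y)^*(1+YY^*)^{-1}(X-Y).$$
Together with $-\log\det(1-Z)\ge\operatorname{Tr}Z$, it bounds the logarithm below by
$$\frac{\|X-Y\|_2^2}{(1+\|X\|^2)(1+\|Y\|^2)} .$$

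Let $j,l$ be the two boundary sites of a vortex on the cut. Then $(A^2)_{jl}=-(B^2)_{jl}=\pm4J_xJ_y$. The Neumann series gives $|(X-Y)_{jl}|\ge cy^{-3}$ for $y\ge y_0(J)$. Integrating over $y$, we find $\mu>0$, independent of $s$ and $L$, such that
$$\tfrac12\operatorname{Tr}f_s(T(A,A))+\tfrac12\operatorname{Tr}f_s(T(B,B))\ge\operatorname{Tr}f_s(T(A,B))+2\mu n .$$
Hence a maximizer of $\operatorname{Tr}f_s(T)+\mu N$ over $\mathcal C$ has no vortex. Otherwise a cut through that vortex would produce a larger value.

For a vortex-free $T\in\mathcal C$, Fourier transform along the rows. At momentum $k$ one obtains a ring whose hopping moduli alternate between $2|J_x+J_ye^{ik}|$ and $2J_z$, whatever the row patterns are. Its eigenvalues are $\pm2\big||J_x+J_ye^{ik}|+J_ze^{iq}\big|$, with $q$ on a shifted grid of $L$ points. For $s>0$, $f_s(t)$ is analytic in $t^2$. Summing first over $q$ and then over $k$ shows that all these traces agree up to an error exponentially small in $L$. So for $H_0$ and fixed $s>0$,
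$$\operatorname{Tr}f_s(\mathsf A_u)-\operatorname{Tr}f_s(\mathsf A_{u_0})\le-\mu N+o(1).\tag{6}$$

**Step 2: removing the cutoff and adding the $D_i$.** Let $\mathsf A^r$ retain only the terms with $r_i\le r$, and put
$$\Phi_r=\operatorname{Tr}f_{1/r}(\mathsf A_u^r)-\operatorname{Tr}f_{1/r}(\mathsf A^r_{u_0}).$$
We claim that $\Phi_{2r}\le\Phi_r+CNr^{-1}\log^5r$ for $2\le r\le L/2$.

Mark the vortices and an $L/10$-dense set of $O(1)$ points. This gives $O(N)$ marks. Around a site at distance $d$ from the marks, $u$ and $u_0$ are gauge equivalent on a ball of radius $d-3$. By (2), for $y\ge1/2r$ the two resolvents at $iy$ differ near that site by at most $Cy^{-2}e^{-cd/r}$. Both $\partial_sf_s$ and $f'_s$ are expressed through these resolvents. So the sites with $d>r\log^2r$ contribute $O(Nr^{-2})$ to either change below. There are at most $CNr^2\log^4r$ other sites.

First lower $s$ from $1/r$ to $1/2r$. Each diagonal entry for $u$ decreases. By (3), each diagonal entry for $u_0$ decreases by at most $Cr^{-3}\log r$.

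Next switch on the terms with $r<r_i\le2r$. Their trace norm per site is $O(r^{-3})$, and $|f_s'|\le1$. This proves the claim.

The same argument and (6) give $\Phi_{r_1}\le-(\mu-C(r_1)\delta)N+o(1)$ for fixed $r_1$. Iterate up to $r\in(L/2,L]$. There $f_{1/r}\ge f_0$, and by (3) the two traces for $u_0$ differ by $O(L^{-1}\log L)$. Therefore
$$\operatorname{Tr}|\mathsf A_u|-\operatorname{Tr}|\mathsf A_{u_0}|\le-\big(\mu-Cr_1^{-1}\log^5r_1-C(r_1)\delta\big)N+o(1).$$
Choose $r_1$ large, then $\delta$ small, then $L$ large. ∎

## 4. Locality

Let $\mathbb E_r$ be the normalized partial trace onto $B_r$, and let $\mathrm t_A(r)=\|A-\mathbb E_rA\|$. For $H=\sum_xh_x$, let $\mathrm t_H$ be the largest such tail of an $h_x$ about its centre. Call $H$ *admissible* if $\|h_x\|\le C_0$ and $\mathrm t_H(r)\le C_0r^{-3.1}$, with $C_0$ fixed.

The next lemma uses the iterated interaction picture of [15].

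**Lemma 6.** Let $H$ be admissible, let $r$ be large, and put $R=r\exp(-(\log\log r)^3)$. If $A$ is supported in $B_{r/2}$ and $|t|\le R$, then $A(t)=e^{itH}Ae^{-itH}$ satisfies
$$\mathrm t_{A(t)}(r)\le\|A\|\Big(e^{-\log^3r}+Cr^3\sum_{s\ge R}s\,\mathrm t_H(s)\Big).$$

*Proof.* Put $n=\log^4r$. Choose radii $s_j=s_{j-1}^{31/30}$ with $s_0\in[n^{100},n^{104}]$, ending at $s_I=R$. Then $I=O(\log\log r)$. Let $H^j$ be the sum of the $h_x$ with $x\in B_{2r}$, each truncated to radius $s_j$. The terms of $H^j-H^{j-1}$ have norm $O(s_j^{-3})$.

Consider terms of radius $s$ and norm $\varepsilon$, one per site, possibly time dependent. By the Lieb–Robinson bound, they enlarge a support by at most $2ns$ in time $O(1/\varepsilon s^2)$, up to relative error $r^Ce^{-n}$.

We claim that $H^j$ enlarges supports by at most $v_j|t|+Cns_j$, up to error $r^{C(j+1)}e^{-n}$, where $v_0=Cns_0^3$ and $v_j=Cnv_{j-1}$. The case $j=0$ is the bound just quoted. For the inductive step, use the interaction picture of $H^{j-1}$ for a time $s_j/v_{j-1}$. The new terms then have radius at most $3s_j$, up to the previous error. So supports grow by at most $Cns_j$ in this time. Repeating over successive time intervals proves the claim.

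Since $v_I=\exp O((\log\log r)^2)$, the total growth is below $r/4$. Also, the $H^I$-evolution of $A$ is strictly supported in $B_{3r}$. Duhamel's formula for $H-H^I$ now gives the remaining error. ∎

### Conventions for one renormalization step

The large parameter is a length $\ell$ with $\ell^{1.02}\le L$. Put
$$b=\ell^{0.01},\qquad\rho=b\ell,\qquad\ell^+=\ell^{1.011}.$$
A quantity is *negligible* if it is $O(e^{-c\log^2\ell})$. We write $X\lesssim Y$ for $X\le\ell^{o(1)}Y+\text{negligible}$, and $A\approx B$ when $\|A-B\|$ is negligible. These bounds are uniform in $L$ and in the data.

An operator is *$(\ell,a)$-localized* if $\mathrm t(r)\le e^{-a\log^2r}$ for all $r\ge\ell$. The input of a step is $(\ell,a)$-localized, with $1\le a\le2$. Within the step, *local* means $(\rho\ell^{o(1)},\,a-o(\log^{-1/2}\ell))$-localized and of norm at most $\ell^C$. In particular, local operators are $(\ell^+,a-\log^{-1/2}\ell)$-localized. The same terms apply to rows and columns with at most $\ell^C$ operator entries.

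An operator has *$H$-transfer* in a set if it changes the energy only by amounts in that set. To *filter* $A$ is to form $\varphi(\operatorname{ad}H)A=\int\check\varphi(t)A(t)\,dt$. Our cutoffs $\varphi$ are sums of $O(\log\ell)$ rescaled Gevrey bumps at dyadic frequencies $\nu\ge c/\rho$. Each has a kernel bounded by $C\nu e^{-c\sqrt{\nu|t|}}$.

For admissible Hamiltonians with local densities, the following rules may be used any bounded number of times.

- **(L1)** Sums and products of local operators are local. So is $[\Sigma w,A]$, and its norm is $\lesssim\rho^2\|w\|\|A\|$.
- **(L2)** Filtering preserves locality and multiplies norms by at most $\ell^{o(1)}$. If $A$ has no transfer in $(-c/\rho,c/\rho)$, then $A=i[H,s]$ with $s$ local and $\|s\|\lesssim\rho\|A\|$.
- **(L3)** The filters of $A$ by $H$ and by $H+\Sigma w$ differ by $\lesssim\rho^3\|w\|\|A\|$.
- **(L4)** If $s$ is local and $\|s\|\le\rho^{-2.2}$, then conjugation by $e^{i\Sigma s}$ preserves locality.

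For (L1), truncate each factor at radius $r/4$. For (L2), use Lemma 6 when $|t|\le R$ and the decay of the kernel otherwise. The exponent $a$ loses only $O((\log\log\ell)^3/\log\ell)$. To find $s$, use the multiplier $(1-\varphi(E))/iE$, whose kernel is $O(e^{-c\sqrt{|t|/\rho}})$. Rule (L3) is Duhamel's formula. Rule (L4) is Lemma 6 for the admissible Hamiltonian $\Sigma s/\rho$ at time $\rho$.

The same proof shows that filtering the input at a fixed frequency keeps it localized at scale $\ell^{1+o(1)}$. None of these rules needs translation invariance.

## 5. Three estimates

### Energy-lowering operators are controlled by the energy

This is Buchholz's argument [10], turned into an operator inequality.

**Lemma 7.** Let $H$ be translation invariant, and let $q$ be a local column with $H$-transfer at most $-\nu$, where $\nu=c/\rho$. Then
$$\Sigma(q^*q)\le\kappa\,(H-E_0)\qquad\text{with }\kappa\lesssim\rho^3\|q\|^2 .$$

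*Proof.* Let $G=\Sigma(q^*q)$, and let $I,J$ label positions and entries. Then $\|G\psi\|^2=\sum\langle q_I\psi,q_Iq_J^*q_J\psi\rangle$.

Pairs of positions within distance $\rho\ell^{o(1)}$ contribute at most $\kappa'\langle\psi,G\psi\rangle$, with $\kappa'\lesssim\rho^2\|q\|^2$. For the other pairs, commute $q_I$ past $q_J^*$. The commutators add a negligible amount to $\kappa'$. Cauchy–Schwarz bounds what remains by $\sum\|q_Jq_I\psi\|^2$. Thus
$$\|G\psi\|^2\le\sum_I\langle q_I\psi,Gq_I\psi\rangle+\kappa'\langle\psi,G\psi\rangle .$$
Let $g_n=\|G\,1_{H-E_0<n\nu}\|$. Then $g_1=0$ and $g_n\le g_{n-1}+\kappa'$.

For the dyadic spectral projections $P_j$ of $(H-E_0)/\nu$, this gives $\|P_iGP_j\|\le C\kappa'2^{\min(i,j)}$. Schur's test yields $G\le C\kappa'\nu^{-1}(H-E_0)$. ∎

### Low-energy expansion of a local operator

Fix a free Hamiltonian of range at most $\ell$. There are two cases.

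- In the *massless case*, $|m|\le10^{-4}/\rho$, and we put $\Lambda=1/\rho$.
- In the *massive case*, $|m|>10^{-4}/\rho$, and we put $\Lambda=10^{-6}/\rho$.

Let $\chi$ be an even cutoff of $\mathsf A_{u_0}$, equal to 1 on $[-2\Lambda,2\Lambda]$ and supported in $[-4\Lambda,4\Lambda]$. It is a real matrix, and it vanishes in the massive case. Let $\theta$ be a cutoff that vanishes below $\Lambda$ and equals 1 from $2\Lambda$ to the top of the spectrum.

Choose $R=\rho\ell^{o(1)}$ with $R\ge\rho\log^{20}\ell$. Let $\varrho(t)$ be the probability density proportional to $e^{-\sqrt{|t|/t_0}}$, where $t_0=\rho\log^3\ell$. In every class $u$ define
$$X=\int\varrho(t)\,e^{it\mathsf A}\theta(\mathsf A)1_{B_R}\theta(\mathsf A)e^{-it\mathsf A}dt,\qquad\mathcal N=d\Gamma(X),\qquad\Pi=Qe^{-M\mathcal N}.$$
Here $d\Gamma$ is second quantization in the positive-energy modes, $Q=Q_{3R}$, and $M=\log^2\ell$. The operator $\mathcal N$ is gauge invariant. By (2) it is local, and it is supported in $B_{3R/2}$ up to a negligible error. So $\Pi$ is local. It suppresses nearby vortices and nearby fermions of energy above $2\Lambda$.

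In the massless case, let $\chi_0$ be the cutoff $\chi$ at the scale $\Lambda/4000$. Normalizing $\chi_0\delta_j$ gives a unit vector $e$ and a *soft Majorana* $\gamma=c(e)$. It is localized near $j$, satisfies $\gamma^2=1$, and changes the energy by at most $10^{-3}\Lambda$.

A soft Majorana at distance $L/3$ commutes with any local $\bar T$ up to a negligible error. So bounds on physical low-energy matrix elements extend to the opposite parity.

Call a physical state of $u_0$ *soft* if its spectral support lies below $E(u_0)+\Lambda/100$. For local $T$,
$$|\mathfrak m^{\rm f}(T)|\lesssim\rho^2\sup\{|\langle\psi,T\psi'\rangle|:\psi,\psi'\text{ soft unit vectors}\}.\tag{7}$$
Indeed, one may replace each plane wave $e$ by $\chi_0(1_{B_r}e)$ with $r=\rho\ell^{o(1)}$. The two agree, up to a negligible error, where $T$ is supported.

For $T$ supported in $B_s$, define $T^{<n}$ as follows. Keep the terms of degree below $n$ in (4), replace each $e_i$ by $1_{B_R}\chi e_i$, and lift using $Q$. Constants are left as scalars.

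**Lemma 8.** Let $n$ be fixed.

(a) In the massless case with $s=\ell^{1+o(1)}$, we have $\|T^{<n}\|\le C\|T\|$ and
$$\|\Pi(T-T^{<n})\Pi\|\lesssim b^{-n}\|T\| .$$
If $T$ has negligible matrix elements between physical states of $u_0$ with energy below $E(u_0)+\Delta/4$, then $T^{<n}\approx0$.

(b) In the massive case with $s\le R/3$, we have $\Pi(T-\omega(T))\Pi\approx0$.

*Proof.* By (1) we can work in the Fock space of $u_0$. There $\Pi=\Gamma(Y)$, the multiplicative second quantization of $Y=e^{-MX}$. Moving $\Gamma(Y)$ through creation and annihilation operators gives, for real $f_i$,
$$\|\Pi:\!c(f_1)\cdots c(f_n)\!:\Pi\|\le\prod_i3\|YP_+f_i\| .$$

Let $e$ be a unit vector supported in $B=B_{s+3}$, and let $f=P_+(1-\chi)e$. Then $\theta(\mathsf A)f=f$, and finite-speed propagation gives $Xf\approx f$. Hence $Yf\approx0$.

Choose the $e_i$ to diagonalize $1_B\chi^21_B$. Then $\sum\|\chi e_i\|=\|\chi1_B\|_1=:\beta$, and $\sum\|YP_+e_i\|\le\beta+\text{negligible}$. In the massive case $\beta=0$, so (4) proves (b).

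In the massless case, $\chi$ is supported on $O(\Lambda^2L^2)$ momenta within $C\Lambda$ of $\pm k_*$. Expand the Fourier kernel $L^{-1}e^{ik\cdot x}$ in powers of $k\mp k_*$. Each monomial is a rank-one matrix, so
$$\beta\le Cs\Lambda\, e^{Cs\Lambda}\lesssim b^{-1}.$$
By (4), the terms of degree at least $n$ contribute $\lesssim\|T\|\sum_{j\ge n}(3\beta)^j/j!$. In the other terms, replacing $e_i$ by $1_{B_R}\chi e_i$ has negligible cost. The same sum bounds $\|T^{<n}\|$.

For the last assertion put $e_i'=\chi e_i/\|\chi e_i\|$, omitting the indices with $\chi e_i=0$. Then $1_B\chi e_i'=\|\chi e_i\|e_i$. So for $I=\{i_1,\dots,i_j\}$,
$$\alpha_I\prod_{i\in I}\|\chi e_i\|=\omega(\partial_{\chi e'_{i_j}}\!\cdots\partial_{\chi e'_{i_1}}\bar T).$$
The right side is a sum of matrix elements between states of excitation energy at most $4n\Lambda$. It is therefore negligible. ∎

### Factoring $1-\Pi$ through energy-lowering operators

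In the massless case, a *reference Hamiltonian* is an admissible, $(\ell,a)$-localized, translation-invariant operator $H^{\rm r}=H^{\rm f}+F$ with $\pm F\le\frac\Delta4N$. This bound implies $FQ_*=0$.

**Lemma 9.** There are a local column $q$ and a local row $Z=QZQ$, both of norm $\lesssim1$ and both commuting with $Q_*$, such that $q$ has $H^{\rm r}$-transfer in $[-C,-\Lambda/4]$ and
$$ZqQ_*\approx(1-\Pi)Q_* .$$

*Proof.* Work first in the Fock space of $u_0$. Let $\gamma$ be a soft Majorana at the origin. The column $\zeta_j=\gamma\,\xi(X^{1/2}\delta_j)$ is even, has transfer in $[-C,-0.9\Lambda]$, and satisfies $\zeta^*\zeta=\mathcal N$. Its norm is too large, so we normalize it.

Let $\varphi$ equal 1 on that transfer interval and be supported in $[-2C,-\Lambda/2]$. For dyadic $1\le n\le\ell^3$ put $G_n=(n+\mathcal N)^{-1}$ and
$$a_n=\sqrt n\int\check\varphi(t)\,\zeta(t)G_n(t)\,dt .$$
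The choice of $\varrho$ gives $\kappa_t^{-1}\mathcal N\le\mathcal N(t)\le\kappa_t\mathcal N$, with $\kappa_t=e^{\sqrt{|t|/t_0}}$. We also have $G_n(t)-G_n=G_n(t)(\mathcal N-\mathcal N(t))G_n$ and $\|\zeta G_n\mathcal N^{1/2}\|\le1$. Hence
$$\|\zeta(t)(G_n(t)-G_n)\psi\|\le(\kappa_t^2-1)\|\zeta G_n\psi\| .$$
Moreover $\int\check\varphi(t)\zeta(t)dt=\zeta$ and $\int|\check\varphi|(\kappa_t^2-1)\,dt=o(1)$. It follows that $\|a_n\psi\|=(1+o(1))\sqrt n\|\zeta G_n\psi\|$. Since $\|\mathcal N\|\le\ell^3$, the column $a=(a_n)$ satisfies
$$a^*a\asymp\sum_n\frac{n\mathcal N}{(n+\mathcal N)^2}\asymp\min(\mathcal N,1),\qquad(1-\Pi)^2\le CM\,a^*a .$$

The trace of $X$ outside $B_{3R/2}$ is negligible. So $X^{1/2}$ is supported there up to a negligible Hilbert–Schmidt error. We may therefore truncate $a$ and $\Pi$ to $a'$ and $\Pi'$ supported in $B_{2R}$, with at most $\ell^3$ entries. Then $(1-\Pi')^2\le CM(a'^*a'+\varepsilon)$ for some negligible $\varepsilon>0$. Put
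$$Z'=(1-\Pi')(a'^*a'+\varepsilon)^{-1}a'^* .$$
This row satisfies $\|Z'\|^2\le CM$ and $\|1-\Pi'-Z'a'\|^2\le CM\varepsilon$.

Let $Z$ be the lift of $Z'$. Let $q$ be the lift of $a'$, filtered by $H^{\rm r}$ with a cutoff equal to 1 on the support of $\varphi$. On the class $u_0$ the evolution is free, so $q\approx a$ there. By (1) the claim holds on all flat classes. ∎

## 6. Decomposing a perturbation

A *vortex term* is a self-adjoint $f=(1-Q_r)f(1-Q_r)$ supported in $B_{r+3}$. It satisfies $\pm\Sigma f\le Cr^2\|f\|N$.

**Proposition 10.** In the massless case, let $w=w^*$ be $(\ell,a)$-localized with $\|w\|\le\epsilon\le2$. Then
$$w=\text{const}+\hat D+f+i[H^{\rm r},s]+p^*q+q^*p+w',\tag{8}$$
where all terms are local, $D$ is quadratic, and $f$ is a vortex term. The columns $p,q$ have $H^{\rm r}$-transfer in $[-C,-\Lambda/16]$. Moreover
$$\|D\|,\|f\|,\|p\|,\|[H^{\rm r},s]\|\lesssim\epsilon,\qquad\|q\|\lesssim1,\qquad\|s\|\lesssim\rho\epsilon,\qquad\|w'\|\lesssim b^{-4}\epsilon,$$
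$$\mathfrak m^{\rm f}(\hat D)\approx\mathfrak m^{\rm f}(w),\qquad\mathfrak m^{\rm f}(w')\approx0 .$$
If $Q_*wQ_*=0$, the first two terms can be omitted, and $\|w'\|\lesssim b^{-n}\epsilon$ for every fixed $n$.

*Proof.* Filter $w$ to transfers in $[-\Delta/4,\Delta/4]$. The removed part is a commutator, by (L2). Truncate the rest, at negligible cost, to an operator $v$ supported in $B_r$ with $r=\ell^{1+o(1)}$. Put $\text{const}+\hat D=v^{<4}$ and $B=v-v^{<4}$. Lemma 8 gives $\|\Pi B\Pi\|\lesssim b^{-4}\epsilon$.

By Proposition 5, $H^{\rm r}\ge E(u_0)+\frac34\Delta$ on states with vortices. So $v$ creates vortices from states below $E(u_0)+\Delta/4$ only with negligible amplitude. Apply Lemma 8(a) to $v(1-Q_{r+3})v$. For every $n$ this gives
$$\|(1-Q)B\Pi\|=\|(1-Q_{r+3})v\Pi\|\lesssim b^{-n}\epsilon .$$

Take $q,Z$ from Lemma 9 and define
$$z=\big[(1-Q)+\tfrac12(Q+\Pi)\big]BZ,\qquad T=B-zq-q^*z^* .$$
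Since $QBQ_*=Q_*BQ_*$, Lemma 9 gives
$$zqQ_*\approx\big[(1-Q)+\tfrac12(Q+\Pi)\big]B(1-\Pi)Q_*,\qquad q^*z^*Q_*\approx\tfrac12(Q-\Pi)B(1+\Pi)Q_* .$$
Subtracting,
$$TQ_*\approx\big((1-Q)B\Pi+\Pi B\Pi\big)Q_* .\tag{9}$$
Truncate $T$ to $T'$, supported in $B_{r'-5}$ with $r'=\rho\ell^{o(1)}$. Put $f=(1-Q_{r'})T'(1-Q_{r'})$ and $w'=T-f$. By (1) and (9), $\|w'\|\lesssim\|TQ_*\|\lesssim b^{-4}\epsilon$.

Suppose $q$ has transfer in $[-C,-\Lambda/4]$. Let $p^*$ be the filter of $z$ by a cutoff equal to 1 on $[\Lambda/8,2C]$ and supported in $[\Lambda/16,4C]$. Then $(z-p^*)q$ has no transfer in $(-\Lambda/8,\Lambda/8)$. It is therefore a commutator, which proves (8).

Since $\chi(k_*)=1$, we have $\mathfrak m^{\rm f}(\hat D)\approx\mathfrak m^{\rm f}(v)$. By (7), $\mathfrak m^{\rm f}(v)\approx\mathfrak m^{\rm f}(w)$. The operator $\Pi$ fixes soft states, so (7) and (9) give $\mathfrak m^{\rm f}(w')\approx\mathfrak m^{\rm f}(B)\approx0$.

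If $Q_*wQ_*=0$, then $\bar v\approx0$. We take $B=v$, and only the first term of (9) remains. ∎

The gain $b^{-4}$ beats the factor $b^3$ from rescaling space and time. This is why the iteration converges.

## 7. The iteration

**Proposition 11.** Let $H=H_0+\Sigma f+\Sigma w$, with both sums inversion symmetric. Let $f$ be a vortex term supported in $B_{\ell_0}$, with $\|f\|\le\ell_0^{-3.5}$. Let $w$ be $(\ell_0,3/2)$-localized, with $\|w\|\le\epsilon_0$ and $\ell_0^{-400}\le\epsilon_0\le\ell_0^{-3.5}$. Put $\eta_0=\epsilon_0\ell_0^{3.2}$. If $\ell_0$ is large, and then $L$ is large, there is a free $H^{\rm f}$ of size $O(\eta_0)$ with the following properties.

(a) The levels $E_j-E_0$ of $H$ and $H^{\rm f}$ agree up to relative error $O(\eta_0+\ell_0^2\|f\|)$ and additive error $O(L^{-1.4})$.

(b) $m=\mathfrak m(w)+O(\eta_0^2)$. If both sums are time-reversal invariant, then $m=0$.

(c) If $|m|$ is bounded below uniformly in $L$, then $H$ is in the Ising phase.

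*Proof.* Put
$$\ell_{i+1}=\ell_i^{1.011},\qquad\epsilon_{i+1}=\epsilon_i\ell_i^{-0.039},\qquad\eta_i=\epsilon_i\ell_i^{3.2}.$$
Then $\ell_i^{-400}\le\epsilon_i\le\ell_i^{-3.5}$ for all $i$, and $\sum\eta_i\le2\eta_0$. We construct Hamiltonians $H_i=H_i^{\rm f}+F_i+\Sigma w_i$ with $\|w_i\|\le\epsilon_i$, starting from $H$ and dropping additive constants.

The density added to $H_i^{\rm r}=H_i^{\rm f}+F_i$ at step $i$ will be local and of norm $\lesssim\epsilon_i$, hence at most $\eta_i\ell_{i+1}^{-3.1}$. So all Hamiltonians stay admissible with one constant $C_0$, and $H_i^{\rm f}$ has size $O(\eta_0)$. The localization exponent stays above 1, because $\sum_i\log^{-1/2}\ell_i$ is small.

**Massless step.** Apply Proposition 10 to $w_i$. Average (8) over inversion, and over time reversal if that is a symmetry; this stacks at most four pairs of columns. Put $S=\Sigma s$. By Taylor's formula, (L1) and (L4),
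$$\tilde H:=e^{iS}H_ie^{-iS}=H_i^{\rm r}+\Sigma\big(\hat D+f+p^*q+q^*p+w'+w''\big),\qquad\|w''\|\lesssim\rho^3\epsilon_i^2 .$$

Now filter $p$ and $q$ with the full Hamiltonian $\tilde H$. Use a cutoff that equals 1 on their $H_i^{\rm r}$-transfer and is supported below $-\Lambda/32$. Call the results $\tilde p,\tilde q$, and let $G=\Sigma(\tilde p^*\tilde q+\tilde q^*\tilde p)$. Cauchy–Schwarz and Lemma 7 give
$$\pm G\le\Sigma\big(\epsilon_i^{-1}\tilde p^*\tilde p+\epsilon_i\tilde q^*\tilde q\big)\le\eta_i\big(\tilde H-E_0(\tilde H)\big).\tag{10}$$
Define $H_{i+1}=\tilde H-G$. By the min–max principle, each $E_j-E_0$ changes by a factor in $[1-\eta_i,1+\eta_i]$. Also, $G$ annihilates all states of $\tilde H$ with energy below $E_0+\Lambda/32$.

Add $\Sigma\hat D$ to $H^{\rm f}_i$ and $\Sigma f$ to $F_i$. Since $\pm\Sigma f\le\eta_iN$, the result is again a reference Hamiltonian. By (L3), the remainder satisfies $\|w_{i+1}-w'\|\lesssim\rho^3\epsilon_i^2$. Hence $\|w_{i+1}\|\lesssim\ell_i^{-0.04}\epsilon_i$, which gives $\|w_{i+1}\|\le\epsilon_{i+1}$.

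**Massive step.** Once the massive case occurs, we stop changing $H^{\rm f}$, so it persists. By (2) and (3), $|\vec d|$ and $P_+$ are analytic in a strip of width $c/\rho$. The four flat vacuum energies therefore agree up to $L^Ce^{-cL/\rho}$. By (5), so do the four vacuum states on $B_{L/5}$.

Let $P$ project onto the three physical vacua, and put $\mathcal D=(1-P)(H^{\rm f}-E_0(H^{\rm f}))$. Then $\mathcal D\ge\frac12|m|(1-P)$ and $\mathcal D\ge\Delta N$. In each class, $H^{\rm f}-E(u)\le2\mathcal D$. The translates of $X$ sum to at most $|B_R|\theta^2$, so
$$\Sigma(1-\Pi)\le\Sigma(1-Q)+M\,\Sigma\mathcal N\le\ell^{o(1)}\rho^3\,\mathcal D .\tag{11}$$
Inductively, $\pm F_i\le C(\eta_0+\ell_0^2\|f\|)\mathcal D$, where $f$ is the initial vortex term. So $P$ is a spectral projection of $H_i^{\rm r}$, with a gap of at least $|m|/4$ above it.

Filter $w_i$ by $H_i^{\rm r}$ to transfers in $[-\Lambda,\Lambda]$, obtaining $v$. Then $w_i-v=i[H_i^{\rm r},s]$. Let $B=v-\omega(w_i)$. The gap gives $(1-P)BP=0$. Lemma 8(b) and $\Pi P=P$ give $PBP\approx0$. Hence $\omega(B^*B)\approx0$.

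Choose $R$ so that $B$ is supported in $B_{R/3}$ up to a negligible error. Lemma 8(b), applied to $B^*B$, gives $B\Pi\approx0$. Thus
$$B\approx(1-\Pi)B(1-\Pi).$$
Add the translates of the right side to $F_i$. By (11), their sum lies between $\pm\eta_i\mathcal D$.

Put $H_{i+1}=e^{i\Sigma s}H_ie^{-i\Sigma s}$. The new remainder has norm $\lesssim\rho^3\|w_i\|^2$. Therefore
$$\|w_{i+1}\|\le\|w_i\|^{1.1}+e^{-c\log^2\ell_i}\le\epsilon_{i+1}.$$
This step uses no symmetry of $F_i$ or of the perturbation.

**Proof of (a).** Stop at the first $i$ with $\ell_i^{1.02}>L$. Then $\|\Sigma w_i\|\le L^2\ell_i^{-3.5}\le L^{-1.4}$. The term $F_i$ is form-bounded by $H_i^{\rm f}-E_0(H_i^{\rm f})$ with the constant stated in (a). Together with (10), this proves (a).

**Proof of (b).** With time-reversal symmetry, $d_3=0$ at every step. In general, let $\mathfrak m_i$ be the mass functional of $H_i^{\rm f}$. A massless step changes the symbol, and hence $k_*$, by $\lesssim\rho^2\epsilon_i$. Since $|\nabla d_3|=O(\eta_0)$, Proposition 10 gives
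$$m_{i+1}=m_i+\mathfrak m_i(w_i)+O(\eta_0\eta_i),\qquad|\mathfrak m_i(w_{i+1})|\lesssim\rho^5\epsilon_i^2 .$$
The projection $P_+(k)$ changes by $\lesssim\min(1,\rho^2\epsilon_i/\operatorname{dist}(k,\pm k_*))$. On a ball of radius $\rho\ell^{o(1)}$, the covariance therefore changes in trace norm by $\lesssim\rho^2(\rho^2\epsilon_i+L^{-2})$. On that ball the plane waves change by a relative amount $\lesssim\rho^3\epsilon_i$. By (5),
$$|\mathfrak m_{i+1}(w_{i+1})|\lesssim\rho^6\epsilon_i^2+\rho^4\epsilon_iL^{-2}.$$
This is at most $\eta_i^2+\eta_i/L$. Sum over $i$, and use $\mathfrak m_0(w)-\mathfrak m(w)\to0$ as $L\to\infty$. This proves (b).

**Proof of (c).** The number of massless steps is now bounded. Since $1.1>1.011$, the norms $\|w_i\|$ and $\|s_i\|$ decay faster than any power of $\ell_i$. The final remainder is thus $O(L^{-\infty})$, which with (10) gives property 1.

Each deleted $G$ annihilates the three lowest states. So the product $U$ of the unitaries $e^{i\Sigma s_i}$ maps their span onto the range of $P$, up to $O(L^{-\infty})$. This is property 3.

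Apply (L4) successively to single-site operators. It shows that $UOU^*$ is supported in $B_{L/6}$, up to $O(L^{-\infty})$, for each fixed local $O$. Such an operator does not connect different flat classes, and their vacua agree on it. This is property 2. ∎

**Proof of Theorem 2.** Take $f=0$, $\epsilon_0=\lambda$ and $\ell_0=\lambda^{-1/100}$, so that $\eta_0=\lambda^{0.968}$. ∎

**Proof of Theorem 3.** Part (c) applies. The fourth level of $H^{\rm f}$ is a one-fermion state in the doubly periodic class, so (3) gives the stated gap.

It remains to treat the three-spin term. Let a site $o$ have neighbours $j_x,j_y,j_z$. For cyclic $(\alpha,\beta,\gamma)$, in the gauge $u=1$,
$$T_\gamma=\sigma^\alpha_{j_\alpha}\sigma^\gamma_o\sigma^\beta_{j_\beta}=-ic_{j_\alpha}c_{j_\beta}.$$
Summing over the two sites of a cell gives $\mathfrak m(T_\gamma)=\pm4\sin\big(k_*\cdot(\delta_\alpha-\delta_\beta)\big)$, with a fixed overall sign. The three numbers $J_\alpha e^{ik_*\cdot\delta_\alpha}$ sum to zero and form a nondegenerate triangle. So the three values $\mathfrak m(T_\gamma)$ are nonzero and have the same sign.

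The three-spin term is a lifted quadratic form plus a vortex term. Put it in the reference Hamiltonian, and choose $\ell_0$ so large that the massive case holds from the start. Only massive steps then occur. They apply to any additional finite-range perturbation of strength at most $\ell_0^{-3.5}$. ∎

## 8. The magnetic field

We prove Theorem 4. Write the field term as $hV=h\sum_eV_e$, where $V_e=-n_\alpha(\sigma_j^\alpha+\sigma_l^\alpha)$ for a bond $e=jl$ of type $\alpha$. The operator $V_e$ flips the fluxes of the two hexagons adjacent to $e$.

**Reduction to order $h^2$.** Take $\ell=h^{-1/200}$ and $H^{\rm r}=H_0$. The last part of Proposition 10 gives
$$V_e=i[H_0,s_e]+y_e+w'_e,\qquad y_e=f_e+p_e^*q_e+q_e^*p_e,\qquad\|w_e'\|\le h^4 .$$
Here $H_0,Q,\Pi,Z,q$ all conserve fluxes, so $s_e$ flips the same fluxes as $V_e$. By averaging, we make the decomposition inversion symmetric and $s_e$ even under time reversal.

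Let $S=\sum s_e$ and $Y=\sum(y_e+w_e')$. Then
$$\tilde H=e^{ihS}(H_0+hV)e^{-ihS}=H_0+hY+h^2V_2+h^3V_3+\Sigma w'',\qquad\|w''\|\lesssim h^4\rho^9,$$
where $V_2=\frac i2[S,V+Y]$ and
$$V_3=-\tfrac13[S,[S,V-Y]]-\tfrac12[S,[S,Y]]=SVS-\tfrac i3[H_0,S^3]-\tfrac12(S^2Y+YS^2).$$

As in the massless step, filter $p_e,q_e$ with $\tilde H$ and delete $h\sum(\tilde p_e^*\tilde q_e+\tilde q_e^*\tilde p_e)$. This changes the levels by a relative amount $\lesssim h\rho^3$ and leaves the lowest states unchanged. What remains is $H_0+h\sum f_e+\Sigma w$, with $\|w\|\lesssim h^2\rho^3$. Proposition 11 applies with $\ell_0=\ell^+$ and $\epsilon_0=h^2\ell_0^3$. It gives
$$m=\mathfrak m(w)+O(h^{3.9}).$$

**Computing the mass.** The term $V_2$ is time-reversal invariant and contributes nothing. The terms $hw_e'$ and $w''$ contribute $O(h^{3.9})$.

Next consider $h(p_e^*q_e-\tilde p_e^*\tilde q_e)$ and its adjoint. The Fourier coefficients of the conical function $|\vec d|$ are $O(|x|^{-3})$. By Poisson summation, the flat vacuum energies of $H_0$ therefore agree up to $O(1/L)$. So soft states lie below $E_0+\Lambda/50$ for large $L$, and $p_e,q_e,y_e$ annihilate them.

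Let $H'=H_0+h\sum y_e$. By Theorem 1 and Lemma 7, $E_0(H')=E_0(H_0)$, and $H'$ agrees with $H_0$ on soft states. So the $H'$-filters of $p_e,q_e$ annihilate soft states as well. The difference $\tilde H-H'$ has density $\lesssim h^2\rho^3$. By (L3), $\tilde p_e$ and $\tilde q_e$ then have norm $\lesssim h^2\rho^6$ on soft states. By (7), these terms contribute $\lesssim h^5\rho^{14}$.

Only $V_3$ remains. Its flux-conserving part comes from the ordered triples $(e_1,e_2,e_3)$ of distinct bonds at a common site. The commutator with $H_0$ contributes zero. The terms with $Y$ as an outer factor contribute $O(h)$ to the coefficient of $h^3$, by (7).

Let $H_K$ denote $H_0$ at $g=0$, with vortex gap $\Delta$. Let $\vartheta$ be a Gevrey step rising from 0 at $\Delta/4$ to 1 at $\Delta/2$. Define
$$t_e=\varphi_g(\operatorname{ad}H_K)V_e,\qquad\varphi_g(E)=\frac{\vartheta(E)}{E+2g}.$$
On a soft eigenvector of energy $E$, the operator $t_e$ acts as $(H_0-E)^{-1}V_e$. The kernel of $\varphi_g$ is integrable. Applying this filter to the decomposition of $V_e$ shows that $t_e=is_e+O(h^4)$ on soft states. By (7), $m=c(g)\,n_xn_yn_z\,h^3+O(h^{3.9})$ for large $L$, where
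$$c(g)\,n_xn_yn_z=\mathfrak m\Big(\sum t_{e_1}^*V_{e_2}t_{e_3}\Big).\tag{12}$$
The sum runs over the twelve ordered triples in a unit cell, and the operators are taken in infinite volume. If this number is nonzero, Proposition 11 gives the Ising phase and the stated gap.

**The zeros of $c$.** Write
$$t_e=\tilde\varphi_g(\operatorname{ad}H_K)\big(1+(\operatorname{ad}H_K)^2\big)V_e,\qquad\tilde\varphi_g=\frac{\varphi_g}{1+E^2}.$$
Every derivative of $\tilde\varphi_g$ is integrable, and depends analytically on $g$ in $L^1$ for $\operatorname{Re}g>-\Delta/8$. By the Lieb–Robinson bound, $t_e$ is then analytic in $g$ as an operator with rapidly decaying tails. Hence $c$ is real analytic on a neighbourhood of $[0,\infty)$.

As $g\to\infty$, $2g\,t_e$ converges in the same sense to $\vartheta(\operatorname{ad}H_K)V_e$, which equals $V_e$ on soft states. Applying (7) with $L\to\infty$ and then $\ell\to\infty$ gives
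$$4g^2c(g)\,n_xn_yn_z\longrightarrow\mathfrak m\Big(\sum V_{e_1}V_{e_2}V_{e_3}\Big).$$
In the sum over orderings at a site $o$, the terms with two or more Pauli matrices at $o$ cancel. What remains is
$$-6\,n_xn_yn_z\Big(\sum_\gamma T_\gamma+\sigma^x_{j_x}\sigma^y_{j_y}\sigma^z_{j_z}\Big).$$
The last product equals $T_\gamma K_\gamma$ for each $\gamma$, where $K_\gamma$ is the bond operator of type $\gamma$ at $o$. Since $\omega(T_\gamma)=0$, its quadratic Wick part is $\sum_\gamma\omega(K_\gamma)T_\gamma$. Therefore
$$\lim_{g\to\infty}4g^2c(g)=-6\sum_\gamma\big(1+\omega(K_\gamma)\big)\,\mathfrak m(T_\gamma).$$
Each $\omega(K_\gamma)$ is the Brillouin-zone average of the cosine of a nonconstant phase, so $|\omega(K_\gamma)|<1$. The $\mathfrak m(T_\gamma)$ are nonzero and share a sign. So the limit is nonzero, and the analytic function $c$ has only finitely many zeros on $[0,\infty)$. ∎
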